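\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{booktabs}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\HD}{\operatorname{HD}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Int}{\mathbb{Z}}
\newcommand{\wild}{\diamondsuit}

\title{Text-to-Pattern Hamming Distances:\\
Faster Algorithms with Wildcards\\ and the Threshold for Near-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
In \emph{Text-to-Pattern Hamming Distances} we count the mismatches between a pattern and
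every window of a length-$n$ text. Its two standard relaxations ask only for the distances up
to~$k$, or for $(1+\epsilon)$-approximations. For approximation, recent work achieves time
$\tilde O(\epsilon^{-2/3}n)$ [Fischer, Kirkpatrick, Nakos '26] and, for patterns of length
$\Theta(n)$, time $\tilde O(n+\epsilon^{-2})$ [Uzna\'nski '26]. We address two questions that
these results leave open.

The first is what happens when the strings contain \emph{wildcards}. Here the best known
dependence on the parameter has remained linear: $\tilde O(nk)$ [Clifford, Efremenko, Porat,
Rothschild, ESA '07] and $\tilde O(\epsilon^{-1}n)$. We improve these bounds to
$\tilde O(nk^{0.619})$ and $\tilde O(\epsilon^{-0.764}n)$. If only one string has wildcards, we
obtain $\tilde O(n\sqrt k)$ and $\tilde O(\epsilon^{-2/3}n)$. The main idea is to translate each
class of symbols by a random offset, which turns sparse recovery for all classes and all
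shifts into a product of polynomial matrices.

The second is how small $\epsilon$ can be in near-linear time, without wildcards. We show that
the threshold is $\epsilon=n^{-1/2}$: a near-linear algorithm for $\epsilon=n^{-1/2-\delta}$
would multiply $N\times N$ matrices polynomially faster than $N^{9/4}$. The previous reduction
from matrix multiplication gave a superlinear bound only below $\epsilon=n^{-3/4}$.
\end{abstract}

\thispagestyle{empty}
\clearpage
\tableofcontents
\thispagestyle{empty}
\clearpage
\setcounter{page}{1}

\section{Introduction}

The input to \emph{Text-to-Pattern Hamming Distances} is a text $T$ of length $n$ and a pattern
$P$ of length $m\le n$. For each shift $i=0,\dots,n-m$ we want the number
\[
  \HD(i)=|\{j : T[i+j]\text{ and }P[j]\text{ mismatch}\}|.
\]
Ever since Fischer and Paterson~\cite{FP74} brought the Fast Fourier Transform (FFT) into
string matching, such problems have also been studied with \emph{wildcards}, or \emph{don't
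cares}. A wildcard~$\wild$ is a symbol that never causes a mismatch.

\paragraph{Exact Algorithms}
One FFT per symbol solves the problem in time $\tilde O(n|\Sigma|)$ over an
alphabet~$\Sigma$~\cite{FP74}, and Abrahamson~\cite{Abr87} achieves $\tilde O(n\sqrt m)$ over
any alphabet. In the \emph{$k$-mismatch} problem we must report $\HD(i)$ if it is at most $k$,
and otherwise only that it exceeds~$k$. For strings without wildcards, Amir, Lewenstein, and
Porat~\cite{ALP04} solved this in time $\tilde O(n\sqrt k)$, and later work reached
$O(n+nk/\sqrt m)$~\cite{GU18,CJVX23}.

\paragraph{Approximation Algorithms}
Karloff~\cite{Kar93} computed $(1+\epsilon)$-approximations of all distances in time
$\tilde O(\epsilon^{-2}n)$, and Kopelowitz and Porat~\cite{KP15,KP18} did so in time
$\tilde O(\epsilon^{-1}n)$. Chan, Jin, Vassilevska Williams, and Xu~\cite{CJVX23} pushed the
exponent of $\epsilon^{-1}$ below~$1$. Fischer, Kirkpatrick, and Nakos~\cite{FKN26} lowered it
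to $2/3$ and asked whether a better dependence is possible. For $n=\Theta(m)$, near-linear
time was first obtained for polynomially small $\epsilon$ in~\cite{CGKKP20}. Very recently
Uzna\'nski~\cite{Uzn26c} achieved time $\tilde O(n+\epsilon^{-2})$, which is near-linear for
all $\epsilon\ge n^{-1/2}$.

The known lower bounds do not say whether this range can be extended. The bound
in~\cite{FKN26} concerns a restricted class of algorithms at $\epsilon=n^{-3/4}$. The reduction
from matrix multiplication in~\cite{GU18} applies to all algorithms, but it gives a
superlinear bound only below $\epsilon=n^{-3/4}$; see~\cite{Uzn26b}.

\paragraph{Wildcards}
Much less is known once wildcards are allowed. The fastest algorithms above use that two
overlapping near-occurrences make the pattern approximately periodic. With wildcards matching
is not transitive, and this argument fails.

Clifford, Efremenko, Porat, and Rothschild~\cite{CEPR10,CEPR09} solved $k$-mismatch with
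wildcards in time $\tilde O(nk)$. The question whether the $\tilde O(n\sqrt k)$ bound extends
to wildcards goes back to their 2007 paper. To our knowledge, no bound of the form
$\tilde O(nk^{1-\delta})$ has been found since, even for wildcards in just one string. For
that case Clifford and Porat~\cite{CP10} gave time $\tilde O(n(mk)^{1/3})$. Better bounds are
known when the wildcards are few or form few contiguous groups~\cite{NR17,BCS24}. For
approximation, the hashing algorithm of~\cite{KP18} tolerates wildcards and runs in time
$\tilde O(\epsilon^{-1}n)$. The faster algorithms~\cite{CJVX23,FKN26,Uzn26c} all use
periodicity to pass from relative to additive error.

\subsection{Our Improvements}

Our first result breaks the linear dependence on $k$. All our algorithms are randomized and
correct with high probability.

\begin{theorem}\label{thm:both}
The $k$-mismatch problem with wildcards in both strings can be solved in time
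$\tilde O(nk^{(\sqrt5-1)/2+\eta})$ for every fixed $\eta>0$, and thus in time
$\tilde O(nk^{0.619})$.
\end{theorem}

If the wildcards are confined to one string, we reach the bound of Amir, Lewenstein, and Porat.

\begin{theorem}\label{thm:one}
The $k$-mismatch problem with wildcards only in the pattern, or only in the text, can be solved
in time $\tilde O(n\sqrt k)$.
\end{theorem}

We then show that an exponent $\gamma$ for $k$-mismatch with wildcards yields the exponent
$2\gamma/(1+\gamma)$ for approximation.

\begin{theorem}\label{thm:approx}
All Hamming distances can be $(1+\epsilon)$-approximated in time $\tilde O(\epsilon^{-0.764}n)$
with wildcards in both strings, and in time $\tilde O(\epsilon^{-2/3}n)$ with wildcards in at
most one string.
\end{theorem}

The second bound contains the main theorem of~\cite{FKN26}, and our proof of it needs neither
periodicity nor Sumset Estimation. Table~\ref{tab:results} summarizes the bounds.

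\begin{table}[t]
\centering
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{@{}llll@{}}
\toprule
\textbf{Problem} & \textbf{Wildcards} & \textbf{Previous} & \textbf{This paper}\\
\midrule
$k$-mismatch & both strings & $\tilde O(nk)$ \cite{CEPR10} & $\tilde O(nk^{0.619})$\\
$k$-mismatch & one string & $\tilde O(n\min\{k,(mk)^{1/3}\})$ \cite{CEPR10,CP10}
  & $\tilde O(nk^{1/2})$\\
approximation & both strings & $\tilde O(\epsilon^{-1}n)$ \cite{KP18}
  & $\tilde O(\epsilon^{-0.764}n)$\\
approximation & one string & $\tilde O(\epsilon^{-1}n)$ \cite{KP18}
  & $\tilde O(\epsilon^{-2/3}n)$\\
\bottomrule
\end{tabular}
\caption{Running times for an unrestricted number of wildcards. Abrahamson's bound
$\tilde O(n\sqrt m)$ also applies in every row.}
\label{tab:results}
\end{table}

\paragraph{When Is Near-Linear Time Possible?}
Our lower bounds apply to arbitrary algorithms and rest on the following assumption.

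\begin{hypothesis}\label{hyp:mm}
For no $\delta>0$ can a randomized word-RAM algorithm compute the integer product of two
$N\times N$ matrices with entries in $\{0,1\}$ in time $O(N^{9/4-\delta})$.
\end{hypothesis}

The exponent of matrix multiplication was recently shown to equal $9/4$~\cite{Ope26a,Ope26b}.
An algorithm refuting the hypothesis would therefore be polynomially faster than every
algebraic algorithm for matrix multiplication.

\begin{theorem}\label{thm:threshold}
Assume Hypothesis~\ref{hyp:mm}, and fix $a\in(1/2,1]$ and $\delta>0$. No algorithm computes
$(1+\epsilon)$-approximate Text-to-Pattern Hamming Distances, without wildcards and for $n=2m$
and $\epsilon=n^{-a}$, in time $O(n^{1+(a-1/2)/4-\delta})$.
\end{theorem}

Together with~\cite{Uzn26c} this determines the threshold under the hypothesis: for
$\epsilon=n^{-a}$, time $n^{1+o(1)}$ is achievable \emph{if and only if} $a\le1/2$. With
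wildcards in both strings there is no such range, so the polynomial factors in
Theorems~\ref{thm:both} and~\ref{thm:approx} cannot be turned into additive terms.

\begin{theorem}\label{thm:wildlb}
Assume Hypothesis~\ref{hyp:mm}, and fix $a\in(0,1)$ and $\delta>0$. For $n=2m$ and wildcards in
both strings, neither $k$-mismatch with $k=\lceil n^a\rceil$ nor $(1+\epsilon)$-approximation
with $\epsilon=n^{-a}$ can be solved in time $O(n^{1+a/8-\delta})$.
\end{theorem}

\paragraph{Are the Exponents Optimal?}
We do not know. We fall short of $\tilde O(n\sqrt k)$ for wildcards in both strings. Our method
would give exponent $1/2$ if matrices could be multiplied in quadratic time, so a new idea is
needed there. Improving Theorem~\ref{thm:one} for any $k$ means beating Abrahamson's bound for
patterns of length $k$, since such a pattern can be padded with wildcards. We do not exclude
small savings of the kind recently found for 3SUM~\cite{AV26}. Finally, beyond the threshold of
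Theorem~\ref{thm:threshold} the true exponent remains open.

\section{Preliminaries}

We write $[N]=\{0,\dots,N-1\}$ and $A+B=\{a+b:a\in A,\,b\in B\}$. We use the word RAM with
$\Theta(\log n)$-bit words. The notation $\tilde O$ hides powers of $\log n$, and \emph{with
high probability} means with probability $1-n^{-c}$ for any desired constant~$c$. We assume
$1\le k\le m$.

A position or symbol is \emph{solid} if it is not a wildcard. After sorting, we may assume that
the solid symbols come from $\Sigma=[2n]$. A \emph{mismatch at shift $i$} is an index $j\in[m]$
such that $T[i+j]$ and $P[j]$ are solid and different. A \emph{match} is an index where they
are solid and equal. A $(1+\epsilon)$-approximation of $\HD(i)$ is a number within
$\epsilon\HD(i)$ of it.

The \emph{correlation} of $x,y:[n]\to\Int$ is $i\mapsto\sum_j x(i+j)y(j)$, where functions are
zero outside their domain. For values bounded by $n^{O(1)}$, FFT computes it in time
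$\tilde O(n)$.

\begin{definition}[Visible and Hidden Mismatches]
Let $h:\Sigma\to[\sigma]$, and call $h(s)$ the \emph{class} of the symbol $s$. A mismatch $j$
at shift $i$ is \emph{hidden} if $h(T[i+j])=h(P[j])$, and \emph{visible} otherwise. We write
$H_h(i)$ for the set of hidden mismatches and $V_h(i)$ for the number of visible ones.
\end{definition}

Thus $\HD(i)=V_h(i)+|H_h(i)|$, and a uniformly random $h$ satisfies
$\Ex|H_h(i)|=\HD(i)/\sigma$. The next lemma is standard~\cite{FP74,Kar93}.

\begin{lemma}\label{lem:basic}
With wildcards in both strings, we can compute
\begin{enumerate}
\item[(1)] all values $V_h(i)$, for a given $h:\Sigma\to[\sigma]$, in time $\tilde O(n\sigma)$;
\item[(2)] values $F(i)$ with $\HD(i)\le F(i)\le2\HD(i)$ for all $i$, with high probability, in
time $\tilde O(n)$.
\end{enumerate}
\end{lemma}
\begin{proof}
One correlation counts the aligned pairs of solid positions. One more per class counts the
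pairs with both symbols in that class. Subtracting gives (1). For (2), take a random
$h:\Sigma\to[2]$. Then $V_h(i)$ lies between $0$ and $\HD(i)$ and has mean $\HD(i)/2$. By
Hoeffding's inequality, the average of $O(\log n)$ independent copies lies between $\HD(i)/3$
and $2\HD(i)/3$ with high probability. Let $F(i)$ be three times this average.
\end{proof}

For the $k$-mismatch problem we call $C=\{i:F(i)\le2k\}$ the set of \emph{candidate} shifts.
Every $i\in C$ has $\HD(i)\le2k$, and every other shift has $\HD(i)>k$. It therefore suffices
to compute $\HD(i)$ for $i\in C$.

We use three further known facts.

\begin{fact}\label{fact:prime}
Let $p_0\ge2$ and let $p$ be a uniformly random prime between $p_0$ and $2p_0$. A fixed nonzero
integer of absolute value at most $2n$ is divisible by $p$ with probability $O(\log n/p_0)$.
\end{fact}

Indeed, the range contains $\Omega(p_0/\log p_0)$ primes, and $O(\log n/\log p_0)$ of them
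divide the integer. We can sample $p$ in time $\tilde O(p_0)$ with a sieve.

\begin{fact}[Cole and Hariharan~\cite{CH02}]\label{fact:sumset}
For nonempty $A,B\subseteq[n]$, the set $A+B$ can be computed with high probability in time
$\tilde O(|A+B|)$.
\end{fact}

\begin{fact}[{Uzna\'nski~\cite[Corollary~1.2]{Uzn26a}, extending~\cite{Ope26a}}]\label{fact:mm}
Fix $\kappa\ge1/2$ and $\eta>0$. Over the rationals, a bilinear algorithm multiplies an
$N\times\lceil N^\kappa\rceil$ matrix by an $\lceil N^\kappa\rceil\times N$ matrix with
$O(N^{1+\kappa+1/(4\kappa)+\eta})$ operations.
\end{fact}

As usual, this algorithm applies one fixed identity recursively to depth $O(\log N)$. It
therefore also works when the entries are polynomials or matrix blocks. After clearing
denominators, the bit lengths of the integers involved grow by only $O(\log N)$ in the linear
steps.

\section{Technical Overview}

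\subsection{Wildcards in Both Strings}

We start from a plan of Kopelowitz and Porat~\cite{KP15}: shrink the alphabet at random, and
repair the resulting error by sparse recovery. Hash the symbols into $\sigma=\sqrt k$ classes.
The visible mismatches are counted in time $\tilde O(n\sqrt k)$. A candidate shift has only
about $\sqrt k$ hidden mismatches, so we can afford to write them all down. The difficulty is
to find them.

If each class held $O(1)$ hidden mismatches, a few correlations per class would locate them.
But all $k$ mismatches at a shift may involve the same pattern symbol, and then all hidden
mismatches lie in one class. This class changes from shift to shift. It seems that every class
must be prepared to recover $\sqrt k$ mismatches, which takes $k$ correlations in total.

Our solution is to let all classes share the same $p\approx\sqrt k$ buckets. Each class $s$
gets a random offset $\tau_s$, and a pattern position $j$ of that class goes to bucket
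$(j+\tau_s)\bmod p$. A random prime $p$ separates mismatches of the same class, and the offsets
separate mismatches of different classes. This leads to the following problem.

\begin{definition}[Bucketed Correlation]
Given $x_s,y_s:[n]\to\Int$ and $\tau_s\in[p]$ for each $s\in[\sigma]$, compute
\[
  Z(i,u)=\sum_{s\in[\sigma]}\ \sum_{j:\;j+\tau_s\equiv u\ (\mathrm{mod}\ p)}x_s(i+j)\,y_s(j)
  \qquad\text{for all } i\in[n],\ u\in[p].
\]
\end{definition}

Computed directly, this still takes $\sigma p$ correlations. However, translating both $x_s$
and $y_s$ by $\tau_s$ preserves their correlation and makes the buckets plain residue classes.
Then $Z$ is the product of a $p\times\sigma$ and a $\sigma\times p$ matrix of polynomials of
degree $O(n/p)$. Matrix multiplication with exponent $\omega$ gives time about
$np^{\omega-1}=nk^{(\omega-1)/2}$. Any $\omega<3$ beats $nk$, and $\omega=9/4$ gives
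$nk^{5/8}$. A slightly rectangular shape gives Theorem~\ref{thm:both}.

Splitting positions by residue and batching the resulting convolutions by matrix
multiplication is an idea from~\cite{CGKKP20}, where it serves to sample positions. We keep all
residues, and use them together with the offsets as a hash table.

\subsection{Wildcards in One String, and Approximation}

If the text is solid, the filtering argument of~\cite{ALP04,CP10} leaves $O(n/\sqrt k)$
candidate shifts. The obstacle has been to verify them, since wildcards break the usual way of
jumping from one mismatch to the next. We verify them all at once. Let $B_s$ be the pattern
positions of a symbol~$s$. Each text position in $C+B_s$ either holds $s$ or causes a mismatch
at a candidate shift. Hence these sumsets have total size $O(n\sqrt k)$, and sparse
convolutions finish the job.

For approximation we count the visible mismatches exactly and estimate only the hidden ones.
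They make up a $1/\sigma$ fraction of the distance, so a sample with
$k\approx\epsilon^{-2}/\sigma$ mismatches suffices. Sampling means replacing the other
positions by wildcards, so the sample is a $k$-mismatch instance.

\subsection{The Threshold}

Indyk's reduction (see~\cite{GU18}) encodes a product of $d\times d$ matrices in strings of
length $O(d^2)$. It needs the exact numbers of matches. We instead take $Q$ independent
products and encode their \emph{Fourier transforms} in strings of length $n=\Theta(Qd^2)$. When
we transform back, an error of $\epsilon n$ per shift shrinks to $\epsilon n/\sqrt Q$ per entry
on average. This is small enough to round when $\epsilon\ll1/(d\sqrt n)$. So any polynomial
gain over $\epsilon=n^{-1/2}$ lets us multiply matrices of polynomial size $d$ in amortized
time about $d^2$.

\section{Mismatches with Wildcards in Both Strings}

Throughout this section let $\kappa=(1+\sqrt5)/4$, so that
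\[
  \kappa+\frac1{4\kappa}=\frac{\sqrt5}2
  \qquad\text{and}\qquad
  \frac{\sqrt5/2}{1+\kappa}=\frac{\sqrt5-1}2 .
\]

\subsection{Computing Bucketed Correlations}

\begin{lemma}\label{lem:bucket}
Let $p=O(n)$ and $\sigma\le\lceil p^\kappa\rceil$, and fix $\eta>0$. Bucketed Correlation with
values bounded by $n^{O(1)}$ can be solved in time $\tilde O(np^{\sqrt5/2+\eta})$.
\end{lemma}
\begin{proof}
For $u,v\in[p]$ and $s\in[\sigma]$ define the Laurent polynomials
\[
  X[v,s]=\sum_{t\in\Int}x_s(v+pt-\tau_s)\,z^{t},
  \qquad
  Y[s,u]=\sum_{t\in\Int}y_s(u+pt-\tau_s)\,z^{-t}.
\]
The coefficient of $z^t$ in the entry $(XY)[v,u]$ is
\[
  \sum_{s\in[\sigma]}\sum_{t'\in\Int}x_s\bigl(v+p(t+t')-\tau_s\bigr)\,y_s(u+pt'-\tau_s).
\]
As $t'$ varies, $j=u+pt'-\tau_s$ runs over the integers with $j+\tau_s\equiv u\pmod p$, and the
argument of $x_s$ is $j+(v-u+pt)$. The coefficient therefore equals $Z(v-u+pt,u)$. To read off
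$Z(i,u)$, take $v=(i+u)\bmod p$ and $t=\lfloor(i+u)/p\rfloor$.

All exponents of $z$ have absolute value $O(n/p)$, so one addition or multiplication of entries
takes time $\tilde O(n/p)$. By Fact~\ref{fact:mm}, computing $XY$ takes
$O(p^{1+\sqrt5/2+\eta})$ such operations. This dominates the time $O(n\sigma+np)$ for reading
the input and writing the output.
\end{proof}

\subsection{Listing the Hidden Mismatches}

\begin{lemma}\label{lem:list}
Let $L\le n^{0.6}+1$ be a positive integer, let $\sigma=\lceil L^\kappa\rceil$, and fix
$\eta>0$. Given $h:\Sigma\to[\sigma]$, we can compute in time $\tilde O(nL^{\sqrt5/2+\eta})$ a
set $H'(i)$ for each shift $i$ such that
\begin{enumerate}
\item[(1)] $H'(i)\subseteq H_h(i)$ always, and
\item[(2)] for each $i$ with $|H_h(i)|\le8L$, we have $H'(i)=H_h(i)$ with probability at least
$3/4$.
\end{enumerate}
\end{lemma}

\begin{algorithm}[t]
\caption{Listing hidden mismatches (Lemma~\ref{lem:list}).}\label{alg:list}
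\begin{algorithmic}[1]
\State Let $p_0=cL\log n$ for a large constant $c$, and let $H'(i)=\emptyset$ for all shifts $i$
\For{$\lceil\log_2(4m)\rceil$ independent rounds}
  \State Draw a random prime $p$ between $p_0$ and $2p_0$
  \State Draw independent uniform offsets $\tau_s\in[p]$ for $s\in[\sigma]$
  \State Compute $S_0$ and $S_1$ from~\eqref{eq:moments} using Lemma~\ref{lem:bucket}
  \ForAll{shifts $i$ and buckets $u\in[p]$ with $S_0(i,u)\neq0$}
    \State Let $j=S_1(i,u)/S_0(i,u)$
    \If{$j$ is an integer and a hidden mismatch at shift $i$} insert $j$ into $H'(i)$
    \EndIf
  \EndFor
\EndFor
\end{algorithmic}
\end{algorithm}

\begin{proof}
We run Algorithm~\ref{alg:list}. In a given round, the \emph{bucket} of a solid pattern
position $j$ is
\[
  b(j)=\bigl(j+\tau_{h(P[j])}\bigr)\bmod p .
\]
To identify a mismatch that is alone in its bucket we use two moments, as in the $1$-mismatch
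algorithm of~\cite{CEPR10}. For $r\in\{0,1\}$ let
\begin{equation}\label{eq:moments}
  S_r(i,u)=\sum_{j\in H_h(i):\;b(j)=u}j^r\,\bigl(T[i+j]-P[j]\bigr)^2 .
\end{equation}

\emph{Running time.}
Matches have $T[i+j]-P[j]=0$. We may therefore extend the sum in~\eqref{eq:moments} to all $j$
in bucket $u$ for which $T[i+j]$ and $P[j]$ are solid and in the same class. For
$e\in\{0,1,2\}$ let $Z_{r,e}$ be the bucketed correlation of
\[
  x_s(j)=\begin{cases}T[j]^{e}&\text{if $T[j]\ne\wild$, $h(T[j])=s$,}\\0&\text{otherwise,}\end{cases}
  \qquad
  y_s(j)=\begin{cases}j^rP[j]^{2-e}&\text{if $P[j]\ne\wild$, $h(P[j])=s$,}\\0&\text{otherwise,}\end{cases}
\]
where $0^0=1$. Expanding the square gives $S_r=Z_{r,2}-2Z_{r,1}+Z_{r,0}$. Since
$L\le p=O(n)$, Lemma~\ref{lem:bucket} applies, and the six calls take time
$\tilde O(nL^{\sqrt5/2+\eta})$. Each of the $O(np)$ ratios is tested in constant time by
looking at $T$, $P$ and $h$, and inserted in time $O(\log n)$. There are $O(\log n)$ rounds.

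\emph{Correctness.}
Property~(1) holds because every index is tested before it is inserted. For~(2), fix a shift
$i$ with $|H_h(i)|\le8L$ and distinct $j,j'\in H_h(i)$. If $P[j]$ and $P[j']$ are in different
classes, their offsets are independent, so $b(j)=b(j')$ has probability at most $1/p_0$. If
they are in the same class, then $b(j)=b(j')$ means that $p$ divides $j-j'$. By
Fact~\ref{fact:prime} this has probability $O(\log n/p_0)$. For large $c$, both probabilities
are at most $1/(16L)$.

By a union bound over $j'$, with probability at least $1/2$ the index $j$ is the only element
of $H_h(i)$ in its bucket~$u$. In that case $S_0(i,u)>0$ and $S_1(i,u)/S_0(i,u)=j$, so $j$ is
inserted. The probability that some element of $H_h(i)$ is missed in all rounds is at most
$m\cdot2^{-\log_2(4m)}=1/4$.
\end{proof}

\subsection{Counting All Mismatches}

\begin{proof}[Proof of Theorem~\ref{thm:both}]
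Compute the candidate set $C$. Let $L=\lceil k^{1/(1+\kappa)}\rceil$ and
$\sigma=\lceil L^\kappa\rceil$. Then $\sigma L\ge k$, and $L\le n^{0.6}+1$ because
$1/(1+\kappa)<0.56$. In one \emph{trial} we draw a uniformly random $h:\Sigma\to[\sigma]$,
apply Lemmas~\ref{lem:basic}(1) and~\ref{lem:list}, and record $V_h(i)+|H'(i)|$ for each
$i\in C$.

The recorded value never exceeds $\HD(i)$. For $i\in C$ we have
$\Ex|H_h(i)|\le2k/\sigma\le2L$, so $|H_h(i)|\le8L$ with probability at least $3/4$ by Markov's
inequality. By Lemma~\ref{lem:list}(2), the recorded value thus equals $\HD(i)$ with
probability at least $1/2$. With high probability, the maximum over $O(\log n)$ independent
trials equals $\HD(i)$ for every $i\in C$.

Since $\kappa<\sqrt5/2$, the total time is
\[
  \tilde O\bigl(nL^{\kappa}+nL^{\sqrt5/2+\eta}\bigr)=\tilde O\bigl(nk^{(\sqrt5-1)/2+\eta}\bigr).
  \qedhere
\]
\end{proof}

\section{Mismatches with Wildcards in One String}

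\subsection{Partial Correlations}

We need to evaluate a correlation at prescribed shifts. This task is known from sparse pattern
matching~\cite{CS98,CH02}. Fischer~\cite{Fis24} calls it Partial Convolution and applies it to
point set matching with mismatches, using a sumset bound similar to ours below. We include a
proof for completeness.

\begin{lemma}\label{lem:partial}
Suppose we are given nonempty sets $B,C\subseteq[n]$ and can test membership in a set $A$ in
constant time. With high probability, we can compute $|\{j\in B:i+j\in A\}|$ for all $i\in C$
in time $\tilde O(|C+B|)$.
\end{lemma}
\begin{proof}
Compute $S=C+B$ by Fact~\ref{fact:sumset}, and note that $|B|,|C|\le|S|$. Start with
$R=A\cap S$ and one zero counter for each $i\in C$. Repeat the following step.

Draw a prime $p$ as in Fact~\ref{fact:prime}, with $p_0=c|S|\log n$ for a large constant~$c$.
Let $R'$ consist of the elements of $R$ that are congruent modulo $p$ to no other element
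of~$S$. One cyclic correlation of length $p$ gives, for each $i\in C$, the number of pairs
$(a,j)\in R'\times B$ with $a\equiv i+j\pmod p$. As $i+j\in S$, this congruence forces $a=i+j$.
Add this number to the counter of~$i$, and remove $R'$ from~$R$.

When $R$ is empty, the counters hold the answers. Each step takes time $\tilde O(|S|)$ and
removes each element of $R$ with probability at least $1/2$. So $O(\log n)$ steps suffice with
high probability.
\end{proof}

\subsection{Wildcards in the Pattern}

\begin{proof}[Proof of Theorem~\ref{thm:one} for a solid text]
Compute the candidate set $C$; we may assume it is nonempty. Let $A_s$ and $B_s$ be the
positions of the symbol $s$ in $T$ and in $P$. Call $s$ \emph{frequent} if
$|A_s|\ge n/\sqrt k$, and \emph{rare} otherwise. There are at most $\sqrt k$ frequent symbols,
and we count their matches with one correlation each.

Since the text is solid, $\HD(i)$ is the number of solid pattern positions minus the number of
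matches. It remains to compute, for $i\in C$, the number $M(i)$ of matches of rare symbols. Let
$B$ be the union of the sets $B_s$ over the rare symbols. Then
\begin{equation}\label{eq:rare}
  \sum_iM(i)\le\sum_{s\text{ rare}}|A_s|\,|B_s|\le\frac{n|B|}{\sqrt k}.
\end{equation}
If $|B|\le4k$, we enumerate all pairs in $A_s\times B_s$ for all rare $s$, in time
$O(n\sqrt k)$.

Now let $|B|>4k$. Every $i\in C$ has at most $2k$ mismatches, so $M(i)\ge|B|-2k\ge|B|/2$.
By~\eqref{eq:rare} this gives $|C|\le2n/\sqrt k$. Consider an element $i+j$ of $C+B_s$, with
$i\in C$ and $j\in B_s$. It is a solid text position. So either it lies in $A_s$, or $j$ is a
mismatch at shift~$i$. Summing over the symbols,
\[
  \sum_s|C+B_s|\le\sum_s|A_s|+\sum_{i\in C}\HD(i)\le n+2k|C|\le n+4n\sqrt k .
\]
We apply Lemma~\ref{lem:partial} to $A_s$, $B_s$ and $C$ for each rare symbol $s$ that occurs
in $P$, and add up the results. This yields $M(i)$ for all $i\in C$ in time
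$\tilde O(n\sqrt k)$.
\end{proof}

\subsection{Wildcards in the Text}

\begin{proof}[Proof of Theorem~\ref{thm:one} for a solid pattern]
We exchange the roles of the two strings. A \emph{dyadic interval} has the form
$I=[t\ell,(t+1)\ell)$ with $\ell$ a power of two, and its \emph{parent} is the dyadic interval
of length $2\ell$ containing it. Each window $[i,i+m)$ is the disjoint union of its $O(\log n)$
maximal dyadic subintervals.

Fix such an interval $I$ of the text. It is maximal in a window exactly if the window contains
$I$ but not its parent. The shifts $i$ for which this happens form an interval. There are at
most $\ell$ of them, since one end of the window must be less than $\ell$ positions beyond $I$,
on the side of its sibling. At these shifts, $T[I]$ is aligned with substrings of one substring
$P_I$ of $P$ of length at most $2\ell$.

We solve $k$-mismatch with the solid text $P_I$ and the pattern $T[I]$. By the previous case
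this takes time $\tilde O(\ell\sqrt k)$, including $O(\log n)$ repetitions to make the error
probability polynomially small in~$n$. For each shift we add the results of its maximal
intervals. If one of them or their sum exceeds $k$, we report $\HD(i)>k$. The dyadic intervals
of the text have total length $O(n\log n)$, so the total time is $\tilde O(n\sqrt k)$.
\end{proof}

\section{Approximate Text-to-Pattern Hamming Distances}

\begin{lemma}\label{lem:reduction}
Fix $\gamma\in(0,1]$, and allow wildcards in the pattern, in the text, or in both. If
$k$-mismatch can be solved in time $\tilde O(nk^\gamma)$, then $(1+\epsilon)$-approximations
can be computed in the same setting in time $\tilde O(\epsilon^{-2\gamma/(1+\gamma)}n)$.
\end{lemma}
\begin{proof}
We may assume $\epsilon\ge1/(3m)$, as this accuracy already determines all distances by
rounding. We also assume that wildcards are allowed in the pattern. Otherwise we sample text
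positions below, with the same analysis. Put
\[
  k=\bigl\lceil\epsilon^{-2/(1+\gamma)}\bigr\rceil,\qquad
  \sigma=\bigl\lceil40\,\epsilon^{-2\gamma/(1+\gamma)}\bigr\rceil,
  \qquad\text{so that}\qquad \sigma k\ge40\,\epsilon^{-2}.
\]
Compute $F$ by Lemma~\ref{lem:basic}(2), and output $0$ wherever $F(i)=0$. For each power of
two $D$ we treat together the shifts with $D/2<F(i)\le D$. They satisfy $D/4<\HD(i)\le D$.

Let $q=\min\{1,k/D\}$. Obtain $P'$ from $P$ by keeping each position independently with
probability $q$ and replacing the others by wildcards. Independently, draw a uniformly random
$h:\Sigma\to[\sigma]$. Let $\HD'$ and $V'_h$ be the analogues of $\HD$ and $V_h$ for $T$ and
$P'$. Our estimate is
\[
  E(i)=V_h(i)+\frac{\HD'(i)-V'_h(i)}{q}.
\]
The numerator is the number of elements of $H_h(i)$ that were kept. Conditioned on $h$, the
estimate therefore has mean $\HD(i)$ and variance $|H_h(i)|(1-q)/q$. If $q=1$, it is exact.
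Otherwise
\[
  \Var[E(i)]\le\frac{\HD(i)}{\sigma q}=\frac{\HD(i)\,D}{\sigma k}
  \le\frac{4\HD(i)^2}{\sigma k}\le\frac{\epsilon^2\HD(i)^2}{10}.
\]
By Chebyshev's inequality, $E(i)$ is a $(1+\epsilon)$-approximation with probability at least
$9/10$.

We compute $V_h$ and $V'_h$ in time $\tilde O(n\sigma)$. For $\HD'$ we run the assumed
algorithm with threshold $\min\{10k,m\}$, in time $\tilde O(nk^\gamma)$. If it reports that the
threshold is exceeded at shift~$i$, we use the estimate $0$. Since $\Ex[\HD'(i)]\le qD\le k$,
the threshold is exceeded with probability at most $1/10$. So each computed estimate is good
with probability at least $3/4$. The medians of $O(\log n)$ independent repetitions are all
good with high probability. Both $\sigma$ and $k^\gamma$ are
$O(\epsilon^{-2\gamma/(1+\gamma)})$, and there are $O(\log n)$ values of~$D$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
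Combine Lemma~\ref{lem:reduction} with Theorems~\ref{thm:both} and~\ref{thm:one}. For
$\gamma=1/2$ the exponent is $2/3$. For $\gamma=(\sqrt5-1)/2$ it is $3-\sqrt5<0.764$, which
leaves room for a small $\eta$.
\end{proof}

\section{Lower Bounds from Matrix Multiplication}

\subsection{Batches of Small Products}

A \emph{$(Q,d)$-batch} consists of $Q$ pairs of $d\times d$ integer matrices with
$O(\log d)$-bit entries. To solve it is to compute all $Q$ products. We first note that
batching gives no polynomial savings.

\begin{lemma}\label{lem:batch}
Fix $c,\delta>0$. Suppose that an algorithm, for every large $d$ and some $Q=Q(d)\le d^c$,
solves $(Q,d)$-batches with high probability in time $\tilde O(Qd^{9/4-\delta})$. Then
Hypothesis~\ref{hyp:mm} is false.
\end{lemma}
\begin{proof}
We may assume $\delta\le1/4$. Given two $N\times N$ matrices, let $d=\lceil N^{1/(1+c)}\rceil$
and cut the matrices into $d\times d$ blocks. Apply Fact~\ref{fact:mm} with $\kappa=1$ to the
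block matrices. This leaves $R=O((N/d)^{9/4+\eta})$ independent products of $d\times d$
matrices with $O(\log d)$-bit entries, and the linear operations on blocks take time
$\tilde O((N/d)^{9/4+\eta}d^2)$. We group the products into $\lceil R/Q\rceil$ batches. As
$Q=O(N/d)$, the total time is
\[
  \tilde O\bigl((N/d)^{9/4+\eta}\,d^{9/4-\delta}\bigr)
  =\tilde O\bigl(N^{9/4+\eta-\delta/(1+c)}\bigr).
\]
Choose $\eta<\delta/(1+c)$.
\end{proof}

Next we apply Indyk's encoding (see~\cite{GU18}) to sequences of matrices.

\begin{lemma}\label{lem:encode}
Let $A_t,B_t\in\{0,1\}^{d\times d}$ for $t\in[Q]$. In time $O(Qd^2)$ we can construct a text
over $[d]\cup\{\#\}$ and a pattern over $[d]\cup\{\$\}$, with $n=2m=16Qd^2$, such that the
following holds. For all $t\in[2Q-1]$ and $x,y\in[d]$ there is an explicit shift $i(t,x,y)$ at
which
\begin{enumerate}
\item[(1)] the number of matches is $\sum_{t'+t''=t}(A_{t'}B_{t''})[x,y]$, and
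\item[(2)] the number of aligned pairs with both symbols in $[d]$ is at most $d^2$ times the
number of pairs $(t',t'')$ with $t'+t''=t$, $A_{t'}\ne0$ and $B_{t''}\ne0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $W=4d^2$, $m=2QW$ and $n=4QW$. Fill the text with $\#$ and the pattern with $\$$. Then set
\begin{align*}
  T[(Q+t')W+2dx+s]&=s&&\text{whenever }A_{t'}[x,s]=1,\\
  P[(Q-1-t'')W+(2d+1)y+s]&=s&&\text{whenever }B_{t''}[s,y]=1.
\end{align*}
The offsets $2dx+s$ and $(2d+1)y+s$ lie in $[W/2]$, and they determine $(x,s)$ and $(y,s)$,
respectively. So no position is assigned twice. Define
\[
  i(t,x,y)=(t+1)W+2dx-(2d+1)y .
\]
This differs from $(t+1)W$ by less than $W/2$, so it is a valid shift.

A text position assigned for $A_{t'}$ and a pattern position assigned for $B_{t''}$ are aligned
at a shift that differs from $(t'+t''+1)W$ by less than $W/2$. That shift can be $i(t,x,y)$
only if $t'+t''=t$. As each matrix accounts for at most $d^2$ positions, this proves~(2).

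The positions assigned for $A_{t'}[x',s]$ and $B_{t''}[s,y']$ are aligned at the shift
$i(t'+t'',x',y')$. The number $2dx-(2d+1)y$ determines $y$ through its residue modulo $2d$, and
then it determines~$x$. Hence the map $i(\cdot,\cdot,\cdot)$ is injective, and (1) follows.
\end{proof}

\subsection{The Threshold for Near-Linear Time}

\begin{lemma}\label{lem:fourier}
Let $Q=d^{O(1)}$ and $n=16Qd^2$, with $d$ large, and let $\epsilon\le1/(d\sqrt n\log^4n)$. With
high probability, a $(Q,d)$-batch can be solved in time $\tilde O(n)$ plus $\log^{O(1)}n$ calls
to a $(1+\epsilon)$-approximation algorithm on strings without wildcards of lengths $n$ and
$n/2$.
\end{lemma}
\begin{proof}
By taking medians of repeated calls, we may assume that all calls are correct with high
probability. By the Chinese Remainder Theorem, it suffices to compute the products modulo each
prime $q=O(\log n)$. Fix $q$, and let the pairs be $(A_f,B_f)$ for $f\in\Int/Q\Int$, with
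entries in $[q]$.

\emph{Step 1: Computing most products.}
We describe a procedure with the following guarantee. With high probability, for every
$(x,y)$, it returns the correct integer $(A_fB_f)[x,y]$ for all but at most $Q/16$ indices~$f$.

Let $\zeta=\exp(2\pi\mathrm i/Q)$. Draw independent uniform signs $\alpha_f,\beta_f$, and
compute by FFT
\[
  \hat A_t=\frac1{\sqrt Q}\sum_f\alpha_f\zeta^{ft}A_f,\qquad
  \hat B_t=\frac1{\sqrt Q}\sum_f\beta_f\zeta^{ft}B_f\qquad(t\in\Int/Q\Int).
\]
By Hoeffding's inequality, with high probability all their entries have absolute value at most
$\lambda=O(q\sqrt{\log n})=O(\log^{3/2}n)$. By orthogonality of characters, their cyclic
convolution is
\begin{equation}\label{eq:conv}
  G_t:=\sum_{t'\in\Int/Q\Int}\hat A_{t'}\hat B_{t-t'}=\sum_f\alpha_f\beta_f\,\zeta^{ft}A_fB_f .
\end{equation}

Split each entry of $\hat A_t$ into the positive and negative parts of its real and imaginary
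parts, and expand these in binary. Up to an entrywise error of $n^{-10}$, which also covers the
rounding errors of the FFT, this gives $\hat A_t=\sum_rc_rA_t^{(r)}$. Here $r$ takes
$O(\log n)$ values and each $A^{(r)}_t$ is a $0/1$ matrix. The complex coefficients $c_r$ do
not depend on $t$ and satisfy $\sum_r|c_r|=O(\lambda)$. Expand $\hat B_t$ in the same way.

For each pair $r,r'$ apply Lemma~\ref{lem:encode} to the sequences $A^{(r)}$ and $B^{(r')}$,
and call the approximation algorithm. It gives each number of matches up to an error of
$\epsilon m$. Adding the results for $t$ and $t+Q$ gives the cyclic convolution of the two
sequences up to an error of $\epsilon n$. We sum these with the weights $c_rc_{r'}$. Since
$\epsilon n\le4\sqrt Q/\log^4n$, we obtain every entry of every $G_t$ with error
\[
  O(\lambda^2\epsilon n)+o(1)\le\sqrt Q/10 .
\]

Now invert~\eqref{eq:conv}, using $A_fB_f=\frac{\alpha_f\beta_f}{Q}\sum_t\zeta^{-ft}G_t$. Fix
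$(x,y)$. Let $E_t$ be the error in $G_t[x,y]$, and let $e_f$ be the resulting error in
$(A_fB_f)[x,y]$. By Parseval's identity,
\[
  \sum_f|e_f|^2=\frac1Q\sum_t|E_t|^2\le\frac Q{100}.
\]
So at most $Q/16$ indices have $|e_f|\ge0.4$. For all others, rounding to the nearest integer
gives the correct entry, also when the inverse FFT is carried out with $O(\log n)$ bits of
precision. Apart from the calls, this step takes time $\tilde O(n)$.

\emph{Step 2: Computing all products.}
The indices that Step~1 gets wrong may depend on its input. We remove this dependence with the
random self-reduction of Blum, Luby, and Rubinfeld~\cite{BLR93}. Write
$A_f\equiv A_f^0+A_f^1$ and $B_f\equiv B_f^0+B_f^1\pmod q$, where all $A^0_f$ and $B^0_f$ are
independent and uniform and all entries lie in $[q]$. For each choice of $u,v\in\{0,1\}$, the
batch $(A_f^u,B_f^v)_f$ is uniformly distributed. Move its pair $f$ to the index $f+\rho$, for
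one uniformly random $\rho\in\Int/Q\Int$, and run Step~1.

For every value of $\rho$ the rotated batch is uniform. Hence the rotated batch, and with it
the whole run of Step~1, is independent of $\rho$. For fixed $f,x,y$, the index $f+\rho$ is
therefore wrong at $(x,y)$ with probability at most $1/16+o(1)$. Adding the results for the
four choices of $(u,v)$ gives $(A_fB_f)[x,y]\bmod q$ with probability at least $3/4-o(1)$.
Entrywise majorities over $O(\log n)$ independent repetitions are all correct with high
probability.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:threshold}]
Suppose that such an algorithm exists. We may decrease $\delta$ so that
$\delta<\min\{a-1/2,\,1/4\}$. Put $b=a-1/2-\delta$, so that $0<b<1/2$. Given $d$, let
$Q=\lceil d^{1/b-2}\rceil$ and $n=16Qd^2$. Then $d=\Theta(n^b)$ and
\[
  \epsilon=n^{-a}=\Theta\Bigl(\frac{n^{-\delta}}{d\sqrt n}\Bigr),
\]
so Lemma~\ref{lem:fourier} applies for large $d$. It solves $(Q,d)$-batches in time
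\[
  \tilde O\bigl(n+n^{1+b/4-3\delta/4}\bigr)
  =\tilde O\bigl(Qd^2+Qd^{9/4-3\delta/(4b)}\bigr)=\tilde O\bigl(Qd^{9/4-\delta}\bigr).
\]
By Lemma~\ref{lem:batch}, this contradicts Hypothesis~\ref{hyp:mm}.
\end{proof}

\subsection{No Near-Linear Range with Wildcards}

With wildcards, we can keep the products apart by a progression-free set, a device familiar
from fast matrix multiplication~\cite{CW90}.

\begin{proof}[Proof of Theorem~\ref{thm:wildlb}]
Suppose that one of the two algorithms exists. Given $d$, let $U$ be the smallest positive
integer such that $n=16Ud^2$ satisfies $n^a>2d^2$. Then $n=\Theta(d^{2/a})$. Behrend's
construction~\cite{Beh46} gives, in time $\tilde O(U)$, a set $S\subseteq[U]$ of size
$Q=U^{1-o(1)}$ in which $t'+t''=2t$ implies $t'=t''=t$.

Consider a $(Q,d)$-batch $(A_t,B_t)$ indexed by $t\in S$. By splitting the entries into signs
and bits, we may assume that the matrices are $0/1$, at the cost of a factor $O(\log^2d)$. Put
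$A_t=B_t=0$ for $t\in[U]\setminus S$. Apply Lemma~\ref{lem:encode} to these sequences of length
$U$, and replace $\#$ and $\$$ by wildcards.

For $t\in S$, the shift $i(2t,x,y)$ has exactly $(A_tB_t)[x,y]$ matches and at most $d^2$
aligned solid pairs. Its distance is thus at most $d^2<n^a/2$. The $k$-mismatch algorithm
reports this distance exactly, and the approximation algorithm determines it after rounding.
One correlation counts the aligned solid pairs, and subtracting the distance gives the number
of matches. The batch is solved in time
\[
  \tilde O\bigl(n+n^{1+a/8-\delta}\bigr)=Qd^{2+o(1)}\bigl(1+d^{1/4-2\delta/a}\bigr).
\]
By Lemma~\ref{lem:batch}, this contradicts Hypothesis~\ref{hyp:mm}.
\end{proof}

\section*{AI Disclosure}
The results, proofs and text of this paper were produced by Claude, an AI model developed by
Anthropic.

\end{document}
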